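# Uniqueness for superprocesses with a state dependent branching rate

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $E$ be a locally compact separable metric space, $\mathcal M$ the space of finite measures on $E$ with the weak topology, and $A$ the generator of a conservative Feller semigroup $P_t$ on $C_0(E)$. Consider continuous $\mathcal M$-valued processes $X_t$ such that, for each $g$ in the domain of $A$,

$$
\begin{aligned}
&M_t(g)=X_t(g)-X_0(g)-\int_0^tX_s\big(Ag+b(X_s,\cdot)g\big)\,ds\quad\text{is a local martingale},\\
&\langle M(g)\rangle_t=\int_0^tX_s\big(\gamma(X_s,\cdot)g^2\big)\,ds .
\end{aligned}\tag{1}
$$

Here $b$ is the growth rate and $\gamma$ the branching rate. When neither depends on the measure the solution is the Dawson–Watanabe superprocess. In general solutions arise as limit points of interacting branching systems [20], and the problem is whether their law is unique.

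Dependence of $b$ on the measure is handled by Dawson's Girsanov theorem [6]. Dependence of the motion on it was treated by Perkins [22] and by Donnelly and Kurtz [9]. Dependence of $\gamma$ has remained open: see [22, Chapter V] and the introduction to [1]. For Fleming–Viot processes Dawson and March [7] obtained uniqueness for rates close to a constant, in a norm too strong to be localized. For finite $E$ the problem was solved in [1], [2], and for a class of systems on countable $E$ in [3].

Here we prove uniqueness for an arbitrary Feller motion, under a Lipschitz or Hölder condition on $\gamma$ and with no smallness assumption (Theorem 4.1). For super-Brownian motion on $\mathbb R^d$, in every dimension and from every finite initial measure, it covers two classes of rates that are bounded above and away from zero. The first consists of those which are Lipschitz in $\mu$ for the uniformly local $H^{-s}$ norm, for some $s>d/2$. The second consists of the rates

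$$
\gamma(\mu,x)=\Phi\big(x,K*\mu(x)\big)\tag{2}
$$

with $\Phi$ Lipschitz and $K$ Hölder continuous of compact support. To our knowledge uniqueness for (2) was not known even for smooth $\Phi$ and $K$.

The method uses Gaussian integration by parts, the constant coefficient case of the derivative formulae of Elworthy and Li [10]. These replace one or two derivatives of a smoothed function by random weights, and after conditioning they give the logarithmic derivative of a density. We smooth a measure by drawing a noisy sample from it, and apply such formulae to the ratio of the laws of the sample under two solutions. They show that the information distinguishing the solutions is destroyed by branching faster than the interaction can supply it.

Poisson samples of superprocesses are studied by Kurtz and Rodrigues [15]. Estimates on the ratio of two solutions are familiar for Fokker–Planck equations [5], and our error terms are commutators in the sense of DiPerna and Lions [8]. Bounding them by the information in a larger sample is adapted from Lacker's entropy hierarchy [16]. In one space dimension there are also results for rates depending on the density of $X_t$, see [21], [14], [19]. For stochastic heat equations with non-degenerate noise, which (1) does not have, see [4] and the recent work of Han [13].

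We write $\mathcal D$ for the set of $g\in C_b(E)$ for which there is $Ag\in C_b(E)$ with $P_tg-g=\int_0^tP_sAg\,ds$. Then (1) extends to $g\in\mathcal D$, on writing $g=(1-A)^{-1}u$ and approximating $u$ boundedly and pointwise from $C_0(E)$. In particular it holds for $g=1$.

## 2 Formulae for a noisy sample

Fix $0<\alpha<\frac12$ and a continuous map $v:E\to\mathbb R^m$ with $\sum_n|v_n|\le1$. For $k\ge1$ set $J=k^{1+\alpha}$. A *sample* of $\mu\in\mathcal M$ is a pair $O=(Z,y)$, where $Z$ is a Poisson random measure of intensity $k\mu$ and

$$
y=J\mu(v)+\sqrt J\,\xi ,
$$

with $\xi$ an independent standard Gaussian vector. For a function $g(Z,y)$ and $x\in E$ write

$$
Sg(\mu)=\mathbf Eg(O),\qquad g^+=g(Z+\delta_x,y),\qquad D_xg=g^+-g .
$$

The symbols $\nabla$ and $\partial_u$ refer to the variable $y$. Differentiating $Sg$ in the direction $\delta_x$ amounts to applying $kD_x+J\partial_{v(x)}$ to $g$, and both parts can be replaced by weights:

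$$
J\,\mathbf E\partial_ug=\sqrt J\,\mathbf E\big[g\langle\xi,u\rangle\big],\qquad
J^2\,\mathbf E\partial_u^2g=J\,\mathbf E\big[g\,(\langle\xi,u\rangle^2-|u|^2)\big],\tag{3}
$$

$$
k\,\mathbf E\int U(Z+\delta_x,y,x)\,\mu(dx)=\mathbf E\int U(Z,y,x)\,Z(dx).\tag{4}
$$

Formulae (3) are the constant coefficient case of the first and second order formulae of [10]. They hold for bounded $g$ which are smooth in $y$ with square integrable derivatives. For bounded Borel $g$ we use them as the definition of the left hand sides. Their counterpart for jumps, (4), is Mecke's formula [17, Theorem 4.1], valid for nonnegative or integrable $U$.

Now let $X$ be a random measure whose mass has all moments, let $\rho=\rho(X)$ satisfy $|\rho|\le1$, and let $O$ be a sample of $X$. Put

$$
f(O)=\mathbf E[\rho\,|\,O],\qquad r=\rho-f,\qquad Y=X(v),\qquad \hat Y=\mathbf E[Y|O],\qquad H(k)=\mathbf Ef^2 .
$$

For functions $U(X,O,x)$ write $I[U]=\mathbf E\int U\,X(dx)$ and $\|U\|^2=I[U^2]$. We shall use

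$$
a=kD_xf,\qquad w=J\partial_{v(x)}f,\qquad q=J^2\partial^2_{v(x)}f,\qquad r^+=\rho-f^+=r-a/k .
$$

**Theorem 2.1** *There is a version of $f$ which is smooth in $y$, with*

$$
\nabla f=\mathbf E[rY|O],\qquad \partial_u^2f=\mathbf E\big[r\langle u,Y-\hat Y\rangle^2\,\big|\,O\big].\tag{5}
$$

*If $U$ depends only on $(O,x)$ and $\|U\|<\infty$, then*

$$
I[r^+U]=0,\qquad k\,I[rU]=I[aU].\tag{6}
$$

*In particular*

$$
I[aw]=kJ\,\mathbf E|\nabla f|^2 .\tag{7}
$$

*Furthermore $H$ is locally Lipschitz, and for almost all $k$*

$$
k^2H'(k)=\|a\|^2+(1+\alpha)\,kJ\,\mathbf E|\nabla f|^2 .\tag{8}
$$

**Proof:** The conditional law of $X$ given $(Z,y)$ is obtained from its conditional law given $Z$ by multiplying by $\exp(\langle y,Y\rangle-J|Y|^2/2)$ and normalizing. This gives the smooth version, and differentiating once and twice gives (5). The derivatives have all moments. So (3) applies, conditionally on $X$, to $f$ and $f^2$, and by (4) also to $f^+$ and $(f^+)^2$.

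By (4),

$$
k\,I[r^+U]=\mathbf E\Big[r\int U(Z-\delta_x,y,x)\,Z(dx)\Big].
$$

This vanishes because $\mathbf E[r|O]=0$, proving (6). Taking $U=w$ we get $I[aw]=kJ\,\mathbf E[r\langle Y,\nabla f\rangle]$, which is (7) by (5).

For the last part note that

$$
H(k)=\sup_{|g|\le1}\mathbf E\big[2\rho\,g(O)-g(O)^2\big],
$$

with the supremum attained at $f$. For a fixed bounded function $G(X,O)$,

$$
\frac{d}{dk}\mathbf EG=I[D_xG]+\frac{dJ}{dk}\,\mathbf E\big[\partial_YG+\tfrac12\Delta G\big].
$$

By (3) this is bounded in terms of $k$, $m$, $\mathbf EX(1)$ and $\sup|G|$. So $H$ is locally Lipschitz. At a point of differentiability $H'(k)$ is the above expression for the maximizer $G=\rho^2-r^2$, namely

$$
I\big[2ra/k-a^2/k^2\big]+\frac{dJ}{dk}\,\mathbf E\big[2r\langle Y,\nabla f\rangle+r\Delta f-|\nabla f|^2\big].
$$

Now (5), (6) and $\mathbf E[r\Delta f]=0$ give (8). ∎

**Remarks:**

1. The first formula in (5) can be written $\nabla f=-J^{-1/2}\mathbf E[r\xi|O]$. This is the conditioned formula of [10, Corollary 3.2], for a quotient of two densities. Identity (8) is of the kind known in estimation theory, cf. [12].

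2. By (7) the Poisson and Gaussian derivatives of $f$ are positively correlated. This will take the place of a non-degeneracy assumption.

## 3 Uniqueness for rates close to one

Our regularity assumption on $\gamma$ is the following. It is checked for the examples in Section 5.

**Condition (L).** There are

- a continuous map $\phi=(\phi_n):E\to\ell^1$, with $\phi_n\in\mathcal D$ and $\sup_x\sum_n(|\phi_n(x)|+|A\phi_n(x)|)<\infty$;
- a bounded Borel map $\psi$ from $E$ to a separable $L^p$ space, $2\le p<\infty$;
- constants $L<\infty$ and $\theta,\kappa\in(0,1]$ with $\kappa(2+\theta)>2$;

such that for all $\mu,\nu\in\mathcal M$, $x\in E$ and $0<\lambda\le1$,

$$
|\gamma(\mu,x)-\gamma(\nu,x)|\le L\Big(\lambda^{\theta}\,|\mu(\psi)-\nu(\psi)|_{L^p}+\lambda^{\theta-1}\,|\mu(\phi)-\nu(\phi)|_\infty\Big)^{\kappa}.
$$

Here $|\cdot|_\infty$ is the $\ell^\infty$ norm. When $\kappa=1$ every $\theta>0$ is allowed.

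**Theorem 3.1** *Let $b$ be bounded and Borel. Let $\gamma$ be continuous on $\mathcal M\times E$, satisfy (L), and take values in $[\frac9{10},\frac{11}{10}]$. Then two solutions of (1) with the same initial law have the same law at each time $T$.*

We first fix notation and estimate how well a sample determines $\gamma$. Conditioning on $\{X_0(1)\le n\}$, we may suppose the initial mass is bounded. By (1) with $g=1$ all moments of $\sup_{t\le T}X_t(1)$ are then finite. Let $\Pi_t^1,\Pi_t^2$ be the laws of the two solutions at time $t$. For each $t$ we apply Section 2 with

$$
X\ \text{ of law }\ \tfrac12(\Pi^1_t+\Pi^2_t),\qquad \rho=\rho_t=\frac{d(\Pi^1_t-\Pi^2_t)}{d(\Pi^1_t+\Pi^2_t)},\qquad v=(\phi_1,\dots,\phi_m).
$$

Changing $L$, we assume $\sum_n|\phi_n|\le1$ and $|\psi|_{L^p}\le1$. All spaces involved are standard Borel, so densities and conditional laws can be chosen jointly measurable in $(t,k)$. Set

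$$
R(t,k)=\mathbf Er^2=\mathbf E\rho_t^2-H(t,k),\qquad \hat\gamma(x)=\mathbf E[\gamma(X,x)|O],\qquad \eta=\sup_x|\gamma(X,x)-\hat\gamma(x)| .
$$

Choose $\alpha<\frac12$ so that

$$
\sigma:=\tfrac12\kappa(1+\alpha\theta)>\tfrac12 .
$$

By Dini's theorem there is a nondecreasing function $m(k)$ such that $\mathbf EX(\sum_{n>m(k)}|\phi_n|)\le e^{-k}$ for all $t\le T$. In the rest of this section $m\ge m(k)$, and constants do not depend on $t\le T$, $k$ or $m$.

Write $W\prec k^s$ if $(\mathbf E|W|^j)^{1/j}\le C_{j,\epsilon}k^{s+\epsilon}$ for all $j\ge1$ and $\epsilon>0$. Such bounds can be multiplied, and are preserved by conditional expectation. For example $X(1)\prec1$ and $Z(1)\prec k$. Suppose $W\prec k^s$, and $U\ge0$ has $L^2$ norm bounded by a power of $k$. Splitting according to whether $W\le k^{s+\epsilon}$ gives, for all $\epsilon,N>0$,

$$
\mathbf E[UW]\le k^{s+\epsilon}\,\mathbf EU+C_{\epsilon,N}\,k^{-N}.\tag{9}
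$$

**Lemma 3.2** *If $u$ is a Borel map from $E$ to the unit ball of a separable $L^p$ space, $2\le p<\infty$, then, with constants independent of $u$,*

$$
|Z(u)/k-X(u)|_{L^p}\prec k^{-1/2}.\tag{10}
$$

*Moreover*

$$
|Y-\hat Y|_\infty\prec J^{-1/2},\qquad \eta\prec k^{-\sigma}.\tag{11}
$$

**Proof:** Given $X$ and $Z(1)=n$, the points of $Z$ are independent with law $X/X(1)$. Since $L^p$ has type 2, the $j$th moment of the norm of a sum of $n$ independent, centred, uniformly bounded variables is at most $C_jn^{j/2}$ [18, Chapter 9]. Together with $|Z(1)-kX(1)|\prec k^{1/2}$ this gives (10).

Let $\mathcal S$ be the set of $n$ such that $|\phi_n|>1/J$ at some point of $Z$. It has at most $JZ(1)$ elements and is independent of $\xi$. Put $\tilde Y_n=y_n/J$ if $n\in\mathcal S$ and $n\le m$, and $\tilde Y_n=0$ otherwise. We claim that

$$
|\tilde Y-X(\phi)|_\infty\prec J^{-1/2}.\tag{12}
$$

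For $n\in\mathcal S$, $n\le m$, the error is $J^{-1/2}|\xi_n|$, and the maximum of these $|\xi_n|$ is $\prec1$. For the other $n$ the error is $|X(\phi_n)|\le X(1)$. So it suffices to show that, outside an event of probability $O(k^{-N})$ for every $N$, all these are at most $J^{-1/2}$.

For $n>m$ this follows from the choice of $m(k)$. For $n\notin\mathcal S$ we may suppose $X(1)\le\frac12\sqrt J$. Then at most $J$ indices have $|X(\phi_n)|>J^{-1/2}$, and for each of them $X(\{|\phi_n|>1/J\})\ge\frac12J^{-1/2}$. The conditional probability that one of them is missing from $\mathcal S$ is at most $J\exp(-\frac12kJ^{-1/2})\le J\exp(-\frac12k^{1/4})$. This proves (12).

Let $X'$ be a conditionally independent copy of $X$ given $O$. Then $(X',O)$ has the law of $(X,O)$, so by (10) and (12)

$$
|X(\psi)-X'(\psi)|_{L^p}\prec k^{-1/2},\qquad |X(\phi)-X'(\phi)|_\infty\prec J^{-1/2}.
$$

Condition (L) with $\lambda=k^{-\alpha/2}$ now gives $\sup_x|\gamma(X,x)-\gamma(X',x)|\prec k^{-\sigma}$. Conditioning on $(X,O)$ yields (11). ∎

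**Proof of Theorem 3.1:** We have $H(0,k)=0$. By Lemma A2 of the appendix, $H(T,k)\le\int_0^T\Theta\,dt$, where

$$
\begin{aligned}
\Theta={}&k\,\mathbf E[\eta^2r^2Z(1)]-I\big[\gamma(\tfrac12a^2+w^2)\big]
+k\,I\big[\gamma\,\{r^+(2w^+-a)+r(q/k-2w)\}\big]\\
&+I\big[b\,\{2r(a+w)-a^2/k\}\big]+2J\,I\big[r\langle Av,\nabla f\rangle\big].
\end{aligned}\tag{13}
$$

Here $\gamma$ and $b$ are evaluated at $(X,x)$. Fix $\beta$ with $\max(2-2\sigma,2\alpha)<\beta<1$, and put

$$
Q=\|a\|^2+\|w\|^2+kJ\,\mathbf E|\nabla f|^2,\qquad \mathcal E=k^\beta R+k^{-1}.
$$

We first show that

$$
k\,\mathbf E[\eta^2r^2Z(1)]+k^2\|\eta r\|^2+k^2\|\eta r^+\|^2+k^{-2}\|q\|^2+k^\alpha\,\mathbf E[r^2(1+X(1))^2]\le C\mathcal E,\tag{14}
$$

$$
\|w^+\|^2\le Q+C\mathcal E.\tag{15}
$$

For the first, second and fifth terms of (14) apply (9) with $U=r^2$, using (11). For the third apply (9) with $U=\int(r^+)^2X(dx)$ and $W=k^2\eta^2$. By (4), $\mathbf EU=\mathbf E[r^2Z(1)/k]$, to which (9) applies again. For the fourth, (5) and $\sum_n|v_n|\le1$ give

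$$
q^2\le J^4\,\mathbf E[r^2|O]\;\mathbf E\big[|Y-\hat Y|_\infty^4\,\big|\,O\big].
$$

So we can use (9) with $U=\mathbf E[r^2|O]$ and $W\prec J^2/k^2=k^{2\alpha}$.

For (15), formula (4) gives

$$
\|w^+\|^2=\frac{J^2}k\,\mathbf E\int\langle v(x),\nabla f\rangle^2Z(dx)\le\|w\|^2+J^2\,\mathbf E\big[|\nabla f|^2W\big],
$$

where $W$ is the Hilbert–Schmidt norm of $Z(v\otimes v)/k-X(v\otimes v)$. By (10), $W\prec k^{-1/2}$. Since $Jk^{-1/2+\epsilon}\le k$ for small $\epsilon$, (15) follows from (9).

Now consider the third term of (13). By (14) and (15), replacing $\gamma$ by $\hat\gamma$ changes it by at most

$$
k\|\eta r^+\|\,\|2w^+-a\|+k\|\eta r\|\,\|q/k-2w\|\le C\big(\sqrt{Q\mathcal E}+\mathcal E\big).
$$

After the replacement, (6) shows that it equals $I[\hat\gamma\,a\,(q/k-2w)]$. Using $|\hat\gamma-1|\le\frac1{10}$, (7) and (14), this is at most

$$
C\sqrt{Q\mathcal E}-2kJ\,\mathbf E|\nabla f|^2+\tfrac1{10}\big(\|a\|^2+\|w\|^2\big).
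$$

The first term of (13) is at most $C\mathcal E$, and the second at most $-\frac9{20}\|a\|^2-\frac9{10}\|w\|^2$. The fourth is at most $C\sqrt{Q\mathcal E}+CQ/k$. The fifth is at most

$$
C\big(kJ\,\mathbf E|\nabla f|^2\big)^{1/2}\big(k^\alpha\,\mathbf E[r^2X(1)^2]\big)^{1/2}\le C\sqrt{Q\mathcal E}.
$$

Adding these, $\Theta\le-\frac13Q+C\sqrt{Q\mathcal E}+C\mathcal E+CQ/k$. Thus there is $k_0$ such that for $k\ge k_0$

$$
H(T,k)+\frac14\int_0^TQ\,dt\le Ck^\beta\bar R(k)+Ck^{-1},\qquad\text{where }\ \bar R(k)=\int_0^TR(t,k)\,dt .\tag{16}
$$

Fix $k_1>k_0$ and take $m=m(k_1)$, so that (16) holds throughout $[k_0,k_1]$. The function $\bar R$ is Lipschitz there, and (8) gives $-k^2\bar R'(k)\le\frac32\int_0^TQ\,dt$ almost everywhere. As $H\ge0$ we obtain

$$
-\bar R'(k)\le Ck^{\beta-2}\bar R(k)+Ck^{-3}.
$$

Since $\beta<1$, the function $k^{\beta-2}$ is integrable at infinity. Gronwall's inequality, run backwards from $k_1$, therefore gives

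$$
\bar R(k)\le C\big(\bar R(k_1)+k^{-2}\big),\qquad k_0\le k\le k_1,\tag{17}
$$

with $C$ independent of $k_1$.

Let $R^0(t,k)=\mathbf E(\rho-\mathbf E[\rho|Z])^2$. This does not depend on $m$, and $R\le R^0\le1$. For $F$ bounded and continuous on $\mathcal M$,

$$
R^0(t,k)\le\mathbf E(\rho-F(Z/k))^2\longrightarrow\mathbf E(\rho-F(X))^2\qquad(k\to\infty).
$$

Such $F$ are dense in $L^2$, so $R^0(t,k)\to0$ for each $t$. From (16) and (17),

$$
\mathbf E\rho_T^2=R(T,k)+H(T,k)\le R^0(T,k)+Ck^\beta\int_0^TR^0(t,k_1)\,dt+Ck^{-1}.
$$

Let $k_1\to\infty$ and then $k\to\infty$. We get $\rho_T=0$, that is $\Pi^1_T=\Pi^2_T$. ∎

**Remark:** The Poisson part of the sample alone would give only $\eta\prec k^{-1/2}$, even for linear $\gamma$. We could then not take $\beta<1$, and (17) would be lost. The Gaussian part is there to make $\sigma>\frac12$.

## 4 For general rates

Problem (1) is the martingale problem for a diffusion operator acting on the functions $F(\mu(1),\mu(g_1),\dots,\mu(g_n))$, with $F\in C_c^\infty$ and $g_i\in\mathcal D$. Two standard results therefore apply.

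(a) If for every initial law the one-dimensional distributions of a solution are unique, then its law is unique and it is a Markov process [11, Theorem 4.4.2].

(b) Suppose a solution exists for every initial law. Suppose $\mathcal M$ is covered by countably many open sets, on each of which the coefficients agree with those of a problem having exactly one solution for every initial law. Then the solution is unique in law [11, Theorems 4.6.1 and 4.6.2]; see also [23] for continuous paths.

Our main result is the following.

**Theorem 4.1** *Let $b$ and $\gamma$ be bounded and continuous on $\mathcal M\times E$, with $\inf\gamma>0$. Assume (L), and that for each $\mu$ the function $1/\gamma(\mu,\cdot)$ is a uniform limit of elements of $\mathcal D$. Then for every initial law on $\mathcal M$ problem (1) has a solution, which is unique in law and is a Markov process.*

**Proof:** Existence is Proposition A3. Fix $\mu_0$ and choose $h\in\mathcal D$ with $|h\gamma(\mu_0,\cdot)-1|\le\frac1{20}$. Then $\inf h>0$. Set

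$$
\gamma_0=h^{-1}\max\big\{\tfrac9{10},\min\{h\gamma,\tfrac{11}{10}\}\big\}.
$$

This is continuous and satisfies (L). The map $\mu\mapsto\mu(\phi)$ is continuous into $\ell^2$, since $\langle\phi(x),\phi(x')\rangle$ is bounded and continuous on $E\times E$. Letting $\mu\to\mu_0$ and then $\lambda\to0$ in (L), we see that $\gamma(\mu,\cdot)\to\gamma(\mu_0,\cdot)$ uniformly. So $\gamma_0=\gamma$ on a neighbourhood of $\mu_0$. Countably many such neighbourhoods cover $\mathcal M$. By (a), (b) and Proposition A3 it is enough to prove that the one-dimensional distributions are unique for $\gamma_0$.

Let $V=Ah/h$ and let $P^V_t$ be the Feynman–Kac semigroup generated by $A-V$. Then $P^V_th=h$, so $g\mapsto h^{-1}P^V_t(hg)$ is a conservative Feller semigroup. Its generator is $A^hg=h^{-1}A(hg)-Vg$, and its space $\mathcal D$ contains $h^{-1}\mathcal D$.

If $X_t$ solves (1) for $(A,b,\gamma_0)$, use the test function $hg$. It shows that $hX_t$ solves (1) for $A^h$ with coefficients

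$$
\tilde b(\nu,x)=b(\nu/h,x)+V(x),\qquad \tilde\gamma(\nu,x)=h(x)\,\gamma_0(\nu/h,x)\in\big[\tfrac9{10},\tfrac{11}{10}\big].
$$

Since $A^h(\phi_n/h)=(A\phi_n-V\phi_n)/h$, condition (L) holds for $\tilde\gamma$ with the maps $\phi/h$ and $\psi/h$. Theorem 3.1 now applies. ∎

**Corollary 4.2** *Let $E$ be compact, $b$ bounded and continuous, and $\phi_1,\dots,\phi_n\in\mathcal D$. Let*

$$
\gamma(\mu,x)=\Phi\big(x,\mu(\phi_1),\dots,\mu(\phi_n)\big),
$$

*where $\Phi$ is continuous, bounded, and bounded away from zero. Suppose $\Phi$ is Hölder continuous of order $\kappa>\frac23$ in the last $n$ variables, uniformly in $x$. Then (1) is well posed.*

**Proof:** Take $\psi=0$ and $\theta=1$ in (L), and note that $\mathcal D$ is dense in $C(E)$. ∎

## 5 For super-Brownian motion

Let $E=\mathbb R^d$ and $A=\frac12\Delta$. More generally $A$ may be the generator of any Lévy process, or of a stochastic differential equation with bounded Lipschitz coefficients. Then $\mathcal D$ contains $C_b^\infty$, so its uniform closure contains all bounded uniformly continuous functions. We take $b$ bounded and continuous.

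Fix $\chi\in C_c^\infty((-\pi,\pi)^d)$ equal to $1$ on $[-1,1]^d$. For $z,n\in\mathbb Z^d$ put $e_{z,n}(x)=\chi(x-z)e^{in\cdot x}$ and $\langle n\rangle=(1+|n|^2)^{1/2}$. The uniformly local $H^{-s}$ norm of a signed measure $\nu$ is given by

$$
|\nu|_{-s}^2=\sup_z\sum_n\langle n\rangle^{-2s}|\nu(e_{z,n})|^2 .
$$

For $s>d/2$ and $u$ supported in a ball of fixed radius, a partition of unity and Fourier expansion give

$$
|\nu(u)|\le C|u|_{H^s}|\nu|_{-s}.\tag{18}
$$

**Theorem 5.1** *Let $\gamma$ be bounded and bounded away from zero, with each $\gamma(\mu,\cdot)$ uniformly continuous. Suppose that for some $s>d/2$*

$$
\sup_x|\gamma(\mu,x)-\gamma(\nu,x)|\le L\,|\mu-\nu|_{-s}^{\kappa},
$$

*where $\kappa=1$, or more generally $\frac2{2+\theta_0}<\kappa\le1$ with $\theta_0=\min\{1,\frac{s-d/2}{d+2}\}$. Then (1) is well posed for every initial law on $\mathcal M$.*

**Proof:** Choose $d/2<s_0<s$ and $s_1>d+2$, and put $s_2=s_0+s_1$. Separating real and imaginary parts, define

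$$
\psi_{z,n}=\langle n\rangle^{-s_0}e_{z,n},\qquad \phi_{z,n}=\langle n\rangle^{-s_1}e_{z,n}.
$$

At each $x$ only boundedly many $z$ contribute. So $\psi$ is bounded in $\ell^2$, while $\phi$ and its first two derivatives are bounded and continuous in $\ell^1$. Hence $A\phi$ is bounded in $\ell^1$. Also

$$
|\nu|_{-s_0}\le|\nu(\psi)|_{\ell^2},\qquad |\nu|_{-s_2}\le C|\nu(\phi)|_\infty .\tag{19}
$$

Let $\theta=\min\{1,(s-s_0)/s_1\}$. Hölder's inequality gives, for every $\lambda>0$,

$$
|\nu|_{-s}\le|\nu|_{-s_0}^{1-\theta}\,|\nu|_{-s_2}^{\theta}\le\lambda^\theta|\nu|_{-s_0}+\lambda^{\theta-1}|\nu|_{-s_2}.
$$

We can make $\theta$ as close to $\theta_0$ as we wish, so (L) holds. As in the proof of Theorem 4.1 it makes $\mu\mapsto\gamma(\mu,\cdot)$ continuous for the uniform norm, so $\gamma$ is jointly continuous. Apply Theorem 4.1. ∎

For rates of the form (2) the regularity required does not grow with the dimension.

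**Theorem 5.2** *Let $K:\mathbb R^d\to\mathbb R^l$ have compact support and be Hölder continuous of some positive order. Let $\Phi:\mathbb R^d\times\mathbb R^l\to\mathbb R$ be uniformly continuous, bounded, bounded away from zero, and uniformly Lipschitz in its second variable. Then (1) with the rate (2) is well posed for every initial law on $\mathcal M$.*

**Proof:** Choose $\tau>0$ smaller than the Hölder exponent of $K$, and $p\ge2$ with $\tau_0=\tau-d/p>0$. The fractional Sobolev space $W^{\tau,p}(\mathbb R^d;\mathbb R^l)$ contains $K$, is isometric to a subspace of an $L^p$ space, and embeds in $C^{\tau_0}$. Define $\psi(x)=K(\cdot-x)$ with values in this space, so that $\nu(\psi)=K*\nu$. Take $\phi$ and $s_2$ as in the last proof.

Let $K_\epsilon$ be a mollification of $K$ at scale $\epsilon\le1$. Then $|K_\epsilon|_{H^{s_2}}\le C\epsilon^{-s_2}$, and by (18) and (19)

$$
|K*\nu(x)|\le|(K-K_\epsilon)*\nu(x)|+|K_\epsilon*\nu(x)|\le C\epsilon^{\tau_0}|\nu(\psi)|_{L^p}+C\epsilon^{-s_2}|\nu(\phi)|_\infty .
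$$

This gives (L) with $\kappa=1$, $\lambda=\epsilon^{\tau_0+s_2}$ and $\theta=\tau_0/(\tau_0+s_2)$. Since $K*\mu$ is uniformly continuous, the remaining hypotheses of Theorem 4.1 follow as before. ∎

**Remarks:**

1. Gaussian and other Schwartz kernels $K$ are covered by Theorem 5.1, on summing (18) over unit cubes.

2. Theorem 5.1 holds on the torus, with $z$ and $\chi$ omitted. On the circle the bounded Lipschitz (Wasserstein) metric is dominated by the $H^{-1}$ norm, so rates which are Lipschitz for that metric are included. For $d\ge2$ we do not prove uniqueness under a Wasserstein Lipschitz condition alone.

3. We have not treated rates which vanish or which depend on the value of a density at a point, nor a state dependent motion. For finite $E$ the results of [1], [2] require less regularity than Corollary 4.2.

## Appendix: Differentiation in time, and existence

The function $f$ of Section 2 need not be in the domain of the generator. It is also undefined on configurations with a double point whenever these form a null set. So some care is needed to obtain (13). In the next two lemmas we use the setting of Section 3, but $k$ and $m$ are fixed and constants may depend on them.

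Let $\tilde P_t$ be the Markov semigroup on samples which moves the points of $Z$ independently according to $P_t$ and leaves $y$ fixed. For bounded Borel $g$ define, by means of (3),

$$
Bg(\mu)=\int S\Big[\tfrac12\gamma(\mu,x)(kD_x+J\partial_{v(x)})^2g+b(\mu,x)(kD_x+J\partial_{v(x)})g+J\partial_{Av(x)}g\Big](\mu)\;\mu(dx).
$$

Thus $B$ is a signed kernel, and $|Bg(\mu)|\le C\mu(1)\sup|g|$.

**Lemma A1** *If $X_t$ solves (1) with bounded initial mass, then for $s\le t$ and bounded Borel $g$*

$$
\mathbf E\,Sg(X_t)=\mathbf E\,S\tilde P_{t-s}g(X_s)+\int_s^t\mathbf E\,B\tilde P_{t-u}g(X_u)\,du .
$$

**Proof:** Take first $g(Z,y)=e^{i\langle\zeta,y\rangle}\prod_{x\in Z}(1-h(x))$, with $0\le h\le1$ in the domain of $A$. Put $U_u=kP_{t-u}h-iJ\langle\zeta,v\rangle$. Then

$$
S\tilde P_{t-u}g(\mu)=\exp\big(-\mu(U_u)-J|\zeta|^2/2\big),
$$

and $kD_x+J\partial_{v(x)}$ acts on $\tilde P_{t-u}g$ as multiplication by $-U_u(x)$. By (1) and Itô's formula the drift of $S\tilde P_{t-u}g(X_u)$ is this process multiplied by

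$$
X_u\big(\tfrac12\gamma U_u^2-bU_u+iJ\langle\zeta,Av\rangle\big).
$$

This product is $B\tilde P_{t-u}g(X_u)$, so the identity holds for such $g$.

Each term in the identity is the integral of $g$ against a finite signed measure. It therefore extends to all $h\in C_0(E)$ with $0\le h\le1$. The resulting functions $g$ are closed under products and conjugation, include $1$, and generate the Borel $\sigma$-field. The monotone class theorem finishes the proof. ∎

**Lemma A2** *With $\Theta$ as in (13), $H(T,k)-H(0,k)\le\int_0^T\Theta\,dt$.*

**Proof:** Write $\mathbf E_t$, $f_t$, $H_t$, $\Theta_t$ for the objects at time $t$. Call a pair $(f,g)$ of Borel functions of the sample *admissible* if $f^2\le g\le1$ everywhere. For such a pair set $G=2\rho f-g$. Then

$$
\mathbf E_tG=H_t-d_t(f,g),\qquad d_t(f,g)=\mathbf E_t(f-f_t)^2+\mathbf E_t(g-f^2)\ge0 .
$$

Put $\Xi_t(f,g)=\mathbf E_t[2\rho\,Bf(X)-Bg(X)]$, so that $|\Xi_t|\le C$. We claim that

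$$
\Xi_t(f,g)\le\Theta_t+C\sqrt{d_t(f,g)}.\tag{20}
$$

Since $D_x^2G=(D_xG)^+-D_xG$, formula (4) gives

$$
\tfrac12k^2I[\gamma D_x^2G]=\tfrac12k\,\mathbf E_t\int\gamma\,D_xG\;Z(dx)-\tfrac12k^2I[\gamma D_xG].\tag{21}
$$

Only the first term on the right involves duplicating a point of $Z$. Admissibility gives

$$
D_xG\le2(\rho-f)D_xf-(D_xf)^2+(g-f^2).
$$

Write $\rho-f=r+(f_t-f)$, where $r=\rho-f_t$. The contributions of $f_t-f$ and $g-f^2$ to that term are at most $C\sqrt{d_t}$. In the contribution of $r$ we may replace $\gamma$ by $\gamma-\hat\gamma$, because $\mathbf E_t[r|O]=0$. Since

$$
2\eta|r|\,|D_xf|-\gamma(D_xf)^2\le2\eta^2r^2,
$$

the first term on the right of (21) is at most $k\,\mathbf E_t[\eta^2r^2Z(1)]+C\sqrt{d_t}$.

The rest of $\Xi_t(f,g)$ is

$$
I\Big[\gamma\big(-\tfrac12k^2D_xG+kJ\partial_vD_xG+\tfrac12J^2\partial_v^2G\big)+b\,(kD_xG+J\partial_vG)+J\partial_{Av}G\Big].
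$$

By (3) and (4) this has the form $\mathbf E_t[GW]$, where $W$ does not depend on $(f,g)$ and is bounded in $L^2$ uniformly in $t\le T$. Replacing $(f,g)$ by $(f_t,f_t^2)$ changes $G$ by at most $5\sqrt{d_t}$ in $L^2$. After this replacement $G=\rho^2-r^2$, and

$$
kD_xG=2r^+a+a^2/k=2ra-a^2/k,
$$

$$
\nabla G=2r\nabla f_t,\qquad J\partial_vD_xG=2r^+w^+-2rw,\qquad \tfrac12J^2\partial_v^2G=rq-w^2 .
$$

These give the last four terms of (13), and (20) is proved.

Fix $t$ and for $s\le t$ let $\pi_s=(\tilde P_{t-s}f_t,\tilde P_{t-s}f_t^2)$, which is admissible by Jensen's inequality. Lemma A1, applied to both solutions, gives

$$
H_t=H_s-d_s(\pi_s)+\int_s^t\Xi_u(\pi_u)\,du .\tag{22}
$$

It follows that $H_t-Ct$ is nonincreasing. So $H$ is differentiable almost everywhere, and $H_T-H_0\le\int_0^TH_t'\,dt$.

Let $t$ be a point of differentiability of $H$ and a Lebesgue point of the bounded function $\Theta$. By (22), $d_s(\pi_s)\to0$ as $s\uparrow t$. Then (20) and (22) give $H'_t\le\Theta_t$, as required. ∎

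Existence is standard, cf. [20]. We give the argument in the generality used in Section 4.

**Proposition A3** *If $b$ and $\gamma\ge0$ are bounded and continuous, (1) has a solution for every initial law.*

**Proof:** By decomposing the initial law we may assume the initial mass is bounded. Define $X^n$ by running, on each interval $[j/n,(j+1)/n]$, the Dawson–Watanabe superprocess [22, Theorem II.5.1] with coefficients frozen at $X^n_{j/n}$.

The moments of $\sup_{t\le T}X^n_t(1)$ are bounded in $n$. For $g\in\mathcal D$ the drift and bracket of $X^n_t(g)$ have densities bounded by $CX_t^n(1)$, so the processes $X^n(g)$ are tight.

For $\chi\in C_0(E)$ with $0\le\chi\le1$ put $u=1-(1-A)^{-1}\chi$. Then $u\ge0$, $Au\le u$, and $u\ge\frac12$ outside a compact set. So $e^{-Ct}X^n_t(u)$ is a supermartingale. Since $u\downarrow0$ as $\chi\uparrow1$, the maximal inequality shows that for each $\epsilon>0$ there is a compact $F\subset E$ with

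$$
\sup_n\mathbf P\Big(\sup_{t\le T}X^n_t(E\setminus F)>\epsilon\Big)<\epsilon .
$$

These two properties imply that $X^n$ is tight in $C([0,\infty);\mathcal M)$ [22, Theorem II.4.1]. The maps $(\mu,\nu)\mapsto\mu(b(\nu,\cdot)g)$ and $(\mu,\nu)\mapsto\mu(\gamma(\nu,\cdot)g^2)$ are continuous. With the moment bounds, this shows that every limit point solves (1). ∎
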